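# Conjugations and real involutions on all simply connected 6-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(X,M)$ in which $X$ is a closed simply connected smooth 6-manifold and $M$ is the fixed set of a smooth conjugation on $X$. Olbermann did this when $X$ is spin with torsion-free homology and $M$ is orientable with no 2-torsion in $H_1(M;\mathbb Z)$. We remove all four hypotheses. More generally, when $H_2(X;\mathbb Z)$ has no 2-torsion, we determine the fixed sets of maximal real involutions on $X$. We also prove that every closed simply connected smooth 6-manifold has infinitely many non-conjugate orientation-reversing involutions. In particular, no such manifold is asymmetric.

## 1. Introduction

Manifolds and involutions are smooth. Unless indicated otherwise, **homology has integer coefficients and cohomology has coefficients in $\mathbb Z_2=\mathbb Z/2$**. We write $\beta(Z)=\dim H^*(Z)$, and $b_3$ for the rational third Betti number.

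Let $\tau$ be an involution of $X$ with fixed set $F$, and put $G=\{1,\tau\}$. Borel cohomology $H_G^*(X)$ is a module over $H_G^*(\mathrm{pt})=\mathbb Z_2[u]$. It has restriction maps
$$\rho:H_G^*(X)\to H^*(X),\qquad r:H_G^*(X)\to H^*(F)[u].$$
Following Hausmann, Holm and Puppe [HHP], $\tau$ is a *conjugation* if $H^{\rm odd}(X)=0$ and there are an additive isomorphism $\kappa:H^{2*}(X)\to H^*(F)$ and an additive section $\sigma$ of $\rho$ such that
$$r\sigma(x)=\kappa(x)u^k+\text{terms of lower degree in }u\qquad(x\in H^{2k}(X)).$$
The map $\kappa$ is then unique and multiplicative [HHP].

### Previous results

The strongest existence theorem I know of is the following.

**Theorem (Olbermann [O2, Theorem 1.4]).** *Let $X$ be a closed simply connected spin 6-manifold whose integral cohomology is free and concentrated in even degrees. Let $M$ be a closed orientable 3-manifold with no 2-torsion in $H_1(M)$. If there is a degree-halving ring isomorphism $H^*(X)\to H^*(M)$, then $X$ has a conjugation with fixed set $M$.*

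These hypotheses force $x^2=0$ for all $x\in H^2(X)$, and Olbermann asks whether this restriction is necessary. Other known results are as follows.

- Every closed connected orientable 3-manifold is the fixed set of a conjugation on *some* simply connected spin 6-manifold [O1].
- Every homotopy $\mathbb{CP}^3$ has a conjugation with fixed set $\mathbb{RP}^3$ [DMS].
- The conjugations on $S^6$ are classified in [O3].
- Every closed simply connected 6-manifold has an orientation-reversing diffeomorphism, with no assertion about its order [Mü].

### New results

**Theorem A.** *Let $X$ be any closed simply connected 6-manifold and $M$ any closed 3-manifold. Then $X$ has a conjugation with fixed set $M$ if and only if $H^3(X)=0$ and there is a degree-halving ring isomorphism $\kappa:H^*(X)\to H^*(M)$ with $\kappa(w_2(X))=w_1(M)$. Every such $\kappa$ is induced by a conjugation.*

*Moreover, every closed simply connected 6-manifold with $H^3(X)=0$ has a conjugation.*

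This answers Olbermann's question. It also covers non-spin $X$, odd torsion in $H_2(X)$, and non-orientable $M$. The condition on $w_2$ is empty when $X$ is spin and $M$ is orientable. In general it does not follow from the ring isomorphism: compare $S^2\times S^4$ with the non-orientable $S^2$-bundle over $S^1$.

We deduce Theorem A from a result which allows $b_3(X)>0$ and disconnected fixed sets. Call an involution of a closed simply connected 6-manifold $X$ *real* if it acts by $-1$ on $H_2(X)$ and its fixed set $F$ is nonempty and purely 3-dimensional. Such an involution reverses orientation. It is *maximal* if the Smith inequality $\beta(F)\le\beta(X)$ is an equality.

A real involution has a *doubling homomorphism*
$$\delta:H_1(F)\to H_2(X)/2,\qquad \delta[c]=[d-\tau d]\quad\text{where }\partial d=c .$$
Changing the 2-chain $d$ by a cycle $b$ changes $[d-\tau d]$ by $2[b]$, so $\delta$ is well defined. The same definition applies to any simply connected manifold with an involution acting by $-1$ on $H_2$, and it is natural for equivariant maps. Let $\delta^*:H^2(X)\to H^1(F)$ be the dual map. It is injective exactly when $\delta$ is onto.

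**Theorem B.** *Let $X$ be a closed simply connected 6-manifold with no 2-torsion in $H_2(X)$. Let $M$ be a nonempty closed 3-manifold, possibly disconnected or non-orientable. Let $\kappa:H^2(X)\to H^1(M)$ be an injective linear map. Then $X$ has a real involution with fixed set $M$ and $\delta^*=\kappa$ if and only if*

1. *$\kappa(w_2(X))=w_1(M)$;*
2. *$\langle xyz,[X]\rangle=\langle\kappa(x)\kappa(y)\kappa(z),[M]\rangle$ for all $x,y,z\in H^2(X)$;*
3. *$\beta(M)\le\beta(X)$.*

*For a maximal real involution on $X$, the map $\delta^*$ is automatically injective. Hence the fixed sets of maximal real involutions on $X$ are exactly the $M$ with $\beta(M)=\beta(X)$ that admit an injective $\kappa$ satisfying (1) and (2).*

The last theorem has no homological hypothesis.

**Theorem C.** *Every closed simply connected 6-manifold has infinitely many pairwise non-conjugate maximal real involutions with connected fixed set.*

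Raymond and Schultz asked whether there is a closed simply connected manifold with no effective action of a nontrivial finite group, or at least with no involution. Dimension 6 has been the main source of candidates; see [P] and [K3], whose corrected examples are non-smoothable. Theorem C shows that there is no smooth example in dimension 6.

### Method

Every relevant bordism class contains a connected sum of real algebraic threefolds (§4). We change the fixed set by equivariant surgery on invariant 2-spheres (§5), and then adjust $b_3$ (§6). No equivariant bordism group has to be computed.

Several ingredients are classical. Real algebraic generators of complex bordism go back to Milnor, and changing a fixed set along a bordism goes back to Conner and Floyd [CF]. Section 6 is a direct treatment of a case of surgery with middle-dimensional fixed set, in the spirit of [D, DMS]. The arguments of §2 are close to those of [vH] and [P, Theorem 5].

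## 2. Cohomology of real involutions

In this section $Y$ is a closed simply connected 6-manifold with an involution whose fixed set $F$ is nonempty and purely 3-dimensional. Let $\iota:F\to Y$ be the inclusion and $\nu$ the normal bundle. We use these standard facts [AP].

- The map $r$ is an isomorphism in degrees above 6. It is injective in all degrees if $\beta(F)=\beta(Y)$.
- There is an exact sequence
$$H_G^{k-1}(Y)\xrightarrow{u}H_G^k(Y)\xrightarrow{\rho}H^k(Y)\xrightarrow{\rm tr}H_G^k(Y)\xrightarrow{u}H_G^{k+1}(Y),$$
with $\rho\circ\mathrm{tr}=1+\tau^*$ and $r\circ \mathrm{tr}=0$. In particular, the kernel of $\rho$ in degree 2 is $\mathbb Z_2u^2$.
- Equivariant maps of closed manifolds have Gysin maps which commute with $\rho$, and $r\iota_!(a)=a\sum_i w_i(\nu)u^{3-i}$.

**Lemma 2.1.**

(a) *If $\alpha\in H^6_G(Y)$ and $r\alpha=au^3$ with $a\in H^3(F)$, then $\langle\rho\alpha,[Y]\rangle=\langle a,[F]\rangle$.*

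(b) *For every lift of $w_2(Y)$ to $H_G^2(Y)$, the coefficient of $u$ in its restriction to $F$ is $w_1(F)$.*

(c) *For $x\in H_3(Y;\mathbb Z_2)$ we have $x\cdot\tau x=x\cdot[F]$.*

*Proof.* (a) The class $\alpha-\iota_!a$ lies in $\ker r$. Since $r$ is injective in degree 7, this class is killed by $u$, and so equals $\mathrm{tr}(z)$ for some $z\in H^6(Y)$. Therefore $\rho\alpha-\rho\iota_!a=z+\tau^*z=0$.

(b) The total equivariant Stiefel–Whitney class of $TY$ restricts on $F$ to
$$w(F)\sum_i w_i(\nu)(1+u)^{3-i}.$$
Its degree 2 part is $u^2+w_1(F)u$ plus an element of $H^2(F)$. Any other lift of $w_2(Y)$ differs from this one by $u^2$.

(c) Let $a$ be Poincaré dual to $x$. Pull back Steenrod's external square of $a$, a class in $H^6_G(Y\times Y)$, along the equivariant map $y\mapsto(y,\tau y)$. The resulting class $\alpha$ satisfies $\rho\alpha=a\,\tau^*a$ and
$$r\alpha=\sum_i Sq^i(a|_F)u^{3-i}=(a|_F)u^3.$$
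Apply (a). ∎

**Lemma 2.2.** *Let $\tau$ be real.*

(a) *If $\tilde x\in H^2_G(Y)$ lifts $x$, then the coefficient of $u$ in $r\tilde x$ is $\delta^*x$. In particular, $\delta^*w_2(Y)=w_1(F)$.*

(b) *Suppose $H_2(Y)$ has no 2-torsion. Then each $x\in H^2(Y)$ has a unique lift $\sigma(x)$ with*
$$r\sigma(x)=(\delta^*x)u+(\delta^*x)^2.$$
*Moreover $\langle xyz,[Y]\rangle=\langle\delta^*x\,\delta^*y\,\delta^*z,[F]\rangle$ for $x,y,z\in H^2(Y)$. If $\tau$ is maximal, then $\delta^*$ is injective.*

*Proof.* (a) Let $G$ act on $S^2$ by reflection. A loop $c$ in $F$ and a null-homotopy of it in $Y$ define an equivariant map $g:S^2\to Y$. It restricts to $c$ on the equator, and $g_*[S^2]\equiv\delta[c]$ modulo 2.

The group $H^2_G(S^2)$ is spanned by $u^2$ and the Gysin class $\theta$ of a fixed point. The class $\rho\theta$ generates $H^2(S^2)$, and $r\theta$ is $u$ times the generator of $H^1(S^1)$. Applying this to $g^*\tilde x$ proves the first claim. The second follows from Lemma 2.1(b).

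(b) The class $x$ is the reduction of an integral class, on which $\tau$ acts by $-1$. Consider the spectral sequence of the Borel fibration with sign-twisted coefficients $\mathbb Z_-$. Row 1 is zero, and row 0 receives no differential because $F\neq\emptyset$. So the integral class lifts to $H^2_G(Y;\mathbb Z_-)$. Let $\sigma(x)$ be the reduction of this lift.

Since $H^2(G;\mathbb Z_-)=0$, the class $\sigma(x)$ vanishes at every fixed point. Thus $r\sigma(x)=(\delta^*x)u+x_2$ with $x_2\in H^2(F)$. Reductions of $\mathbb Z_-$-classes are killed by $Sq^1+u$, which gives $x_2=(\delta^*x)^2$. The lift is unique, and hence linear in $x$, because two lifts differ by a multiple of $u^2$.

Lemma 2.1(a), applied to $\sigma(x)\sigma(y)\sigma(z)$, gives the product formula. If $\tau$ is maximal, then $r$ is injective, so $\delta^*x=0$ implies $x=0$. ∎

**Lemma 2.3.** *Let $\tau$ be real, let $H_2(Y)$ have no 2-torsion, and let $\delta$ be onto. Put $N=(1+\tau)H_3(Y;\mathbb Z_2)$, and let $F_1,\dots,F_s$ be the components of $F$.*

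(a) *$\beta(Y)-\beta(F)=2\dim N$.*

(b) *The classes $[F_i]$ span a subspace of dimension at least $s-1$ in $H_3(Y;\mathbb Z_2)/N$.*

(c) *If $H^3(Y)=0$, $F$ is connected and $\delta^*$ is bijective, then $\tau$ is a conjugation, and $\kappa=\delta^*$ on $H^2(Y)$.*

*Proof.* (a) Every class of even degree lies in the image of $\rho$. In degree 2 this is Lemma 2.2. In degree 4, use the classes $g_!(1)$ for equivariant maps $g:S^2\to Y$; their images span $H^4(Y)$ because $\delta$ is onto. In degree 6, use the Gysin class of a fixed point.

Consequently no differential leaves an even row of the spectral sequence $H^p(G;H^q(Y))\Rightarrow H^{p+q}_G(Y)$. Rows 1 and 5 vanish, so the only possible differentials go from row 3 to rows 2 and 0.

Let $x_i$ be a basis of $H^2(Y)$. For $k\ge2$, the classes $u^k$ and $u^{k-2}\sigma(x_i)$ have filtration at least $k-2$. They are linearly independent, because their restrictions to $F$ are. So rows 0 and 2 receive no differential, and the spectral sequence collapses.

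For $p>0$ we have $\dim H^p(G;H^3(Y))=\dim H^3(Y)-2\dim N$. Hence, for $k>6$,
$$\beta(F)=\dim H^k_G(Y)=\beta(Y)-2\dim N .$$

(b) Suppose $\sum_{i\in I}[F_i]\in N$. Let $\alpha\in H^3_G(Y)$ be the Gysin class of $\bigcup_{i\in I}F_i$. Then $\rho\alpha=\rho\,\mathrm{tr}(z)$ for some $z$, so
$$\alpha=\mathrm{tr}(z)+u\sigma(x)+\varepsilon u^3$$
for some $x\in H^2(Y)$ and $\varepsilon\in\mathbb Z_2$. The right side restricts to $\varepsilon u^3$ at every fixed point. The left side restricts to $u^3$ at points of $F_i$ with $i\in I$, and to 0 at the other fixed points. So $I$ is empty or consists of all indices.

(c) In degree 2 we have $\sigma$ and $\kappa=\delta^*$. In degree 6 use the Gysin class of a fixed point, which restricts to $u^3$ times the generator of $H^3(F)$.

For $y$ in a basis of $H^4(Y)$, choose a lift and write its restriction as $y_0u^4+y_1u^3+y_2u^2+y_3u$. By subtracting a multiple of $u^4$ and a class $u^2\sigma(x)$, we arrange that $y_0=y_1=0$. Call the corrected lift $\sigma(y)$, let $\kappa(y)$ be the coefficient of $u^2$ in its restriction, and extend linearly. Lemma 2.1(a), applied to $\sigma(x)\sigma(y)$, gives
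$$\langle xy,[Y]\rangle=\langle\kappa(x)\kappa(y),[F]\rangle\qquad(x\in H^2(Y),\ y\in H^4(Y)).\tag{2.1}$$
By Poincaré duality, $\kappa:H^4(Y)\to H^2(F)$ is bijective. ∎

## 3. Marked manifolds

Fix a finitely generated abelian group $A$ and a homomorphism $w:A\to\mathbb Z_2$. A *marked manifold* $(Y,f)$ is a closed oriented simply connected 6-manifold $Y$ with a homomorphism $f:H_2(Y)\to A$ such that $wf=w_2(Y)$. We also regard $f$ as a class in $H^2(Y;A)$.

Let $B$ be the homotopy pullback of
$$K(A,2)\xrightarrow{w}K(\mathbb Z_2,2)\xleftarrow{w_2}BSO.$$
Since $H^1(Y)=0$, a marking determines a normal $B$-structure on $Y$. It therefore determines a class in the 6-dimensional $B$-bordism group, which we denote by $\Omega(A,w)$. An oriented bordism $Z$ between marked manifolds is a $B$-bordism whenever the markings extend to a class $f\in H^2(Z;A)$ with $w_*f=w_2(Z)$. Connected sum represents addition.

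**Proposition 3.1.** *Let $(Y_0,f_0)$ and $(Y_1,f_1)$ be bordant. Suppose that both $f_i$ are isomorphisms and that $b_3(Y_0)=b_3(Y_1)$. Then there is a diffeomorphism $g:Y_0\to Y_1$ with $f_1g_*=f_0$.*

This is known: the existence of a diffeomorphism is the case $q=3$ of [K2, Theorem D]. We recall the argument because we need the equation $f_1g_*=f_0$.

*Proof.* By surgery below the middle dimension [K2, Proposition 4], choose a simply connected bordism $Z$ for which $H_2(Z)\to A$ is an isomorphism. Both pairs $(Z,Y_i)$ are 2-connected, so $Z$ has a handle decomposition with only 3-handles and 4-handles.

Both maps $H_2(Y_i)\to H_2(Z)$ are injective, so the 3-handles seen from either end are trivially attached. The middle level is therefore
$$L\cong Y_0\,\#\,k(S^3\times S^3)\cong Y_1\,\#\,k(S^3\times S^3),$$
with the same $k$ because the Betti numbers agree. The belt spheres of the 3-handles form a basis of an isotropic direct summand of the symplectic lattice $H_3(L)/\mathrm{Tors}$. So do the attaching spheres of the 4-handles.

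By [W1, Theorem 1], $L=L_0\,\#\,n(S^3\times S^3)$ with $b_3(L_0)=0$. Every element of $Sp_{2n}(\mathbb Z)$ is induced by a diffeomorphism of $\#\,n(S^3\times S^3)$ fixing a disc [K1]. It is therefore induced by a diffeomorphism of $L$ acting trivially on $H_2(L)$.

Cut $Z$ along $L$ and reglue by such a diffeomorphism, chosen so that the two families of spheres become algebraically dual. The result is an $h$-cobordism inducing $f_1^{-1}f_0$ on $H_2$. Apply the $h$-cobordism theorem. ∎

### Surgeries

Let $Y$ be a closed simply connected 6-manifold. Let $T$ be the trace of surgeries on disjoint framed 2-spheres, or on disjoint framed 3-spheres, and let $Y'$ be the result. Then $T$ and $Y'$ are simply connected. We use the following facts.

**(S1)** For 2-spheres with classes $a_i$, we have $H_2(Y')\cong H_2(T)=H_2(Y)/\langle a_i\rangle$. A class $a$ is represented by a framed embedded sphere exactly when $w_2(a)=0$. The result of surgery on it depends, up to diffeomorphism, only on $a$. Indeed, homotopic embedded 2-spheres in a 6-manifold are isotopic, and $\pi_2(SO(4))=0$.

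**(S2)** Every class in $H_3(Y)$ is represented by a framed embedded 3-sphere, by the Hurewicz theorem, the Whitney trick and $\pi_2(SO(3))=0$. Suppose the classes of the surgery spheres are part of a basis of $H_3(Y)/\mathrm{Tors}$. They then have dual classes, so their meridians are null-homologous in the complement. Hence $H_2(Y')\cong H_2(T)\cong H_2(Y)$. By Euler characteristic, $b_3$ drops by 2 for each sphere.

**(S3)** A marking of $Y$ which vanishes on the surgery 2-spheres factors through $H_2(T)$. It induces a marking of $Y'$, and $T$ is a bordism of marked manifolds. If the surgery is equivariant for a real involution, then $\tau$ acts by $-1$ on $H_2(T)$, since $H_2(Y)\to H_2(T)$ is onto. In the situations of (S1) and (S2) it therefore acts by $-1$ on $H_2(Y')$, and the doubling homomorphisms of $Y$, $T$ and $Y'$ commute with the inclusions.

**Lemma 3.2.** *Every closed simply connected 6-manifold $X$ is obtained by successive surgeries on 2-spheres from a closed simply connected $X'$ with $H_3(X')=0$ and $H_2(X')$ free.*

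*Proof.* Let $z$ belong to a generating set of $H_3(X)$ of minimal size. Do surgery on a sphere representing $z$, with trace $T$ and result $X_1$. Up to homotopy $T$ is $X_1$ with a 3-cell attached, so $H_3(X_1)$ injects into $H_3(T)=H_3(X)/\langle z\rangle$. Thus $H_3(X_1)$ needs fewer generators than $H_3(X)$.

Repeating this gives $X'$ with $H_3(X')=0$. By duality, $\mathrm{Tors}\,H_2(X')\cong\mathrm{Tors}\,H_3(X')=0$. The inverse surgeries are surgeries on 2-spheres. ∎

## 4. Real representatives of bordism classes

Call a real involution *good* if its fixed set is connected and $\delta$ is onto. Our *models* are
$$\mathbb{CP}^3,\qquad\mathbb{CP}^2\times\mathbb{CP}^1,\qquad Q=(\mathbb{CP}^1)^3,\qquad H_{2,2}=\Big\{\sum x_iy_i=0\Big\}\subset\mathbb{CP}^2\times\mathbb{CP}^2,$$
with either orientation and with complex conjugation.

Each model is good. Its real locus is connected, and its second homology is generated by invariant projective lines with real points. For $H_{2,2}$, the real locus is an $\mathbb{RP}^1$-bundle over $\mathbb{RP}^2$, and the lines are fibres of the two projections over real points.

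Write $\mathbb R^{p,q}$ for the sum of $p$ trivial and $q$ sign representations of $G$. The tangent representation at a fixed point of a real involution is $\mathbb R^{3,3}$, which has an orientation-reversing equivariant automorphism. So oriented connected sums can be formed equivariantly at fixed points. The doubling homomorphism of the sum is the direct sum of those of the summands. In particular, a connected sum of good involutions is good.

**Proposition 4.1.** *Let $X$ be any closed oriented simply connected 6-manifold, and put $A=H_2(X)$, $w=w_2(X)$. There is a marked manifold $(Y,f)$ bordant to $(X,\mathrm{id})$ such that $f$ is an isomorphism and $Y$ has a good involution.*

*Proof.* **Step 1: $[X,\mathrm{id}]$ is a sum of classes of marked models.**

Take $X'$ as in Lemma 3.2, and let $j:H_2(X')\to A$ be the quotient map. The trace of the surgeries shows that $[X,\mathrm{id}]=[X',j]$. Markings and bordisms can be composed with $j$, so it suffices to treat $X'$. For this step we may therefore assume $A=\mathbb Z^m$. A marking is then a tuple of integral classes $v_1,\dots,v_m$ of degree 2.

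*Suppose $w\neq0$.* Choose the basis so that $v_1$ reduces to $w_2(X)$. By [W1, Theorem 9], every integral lift of $w_2(X)$ is the first Chern class of an almost complex structure on $X$. So $[X,\mathrm{id}]$ lies in the image of
$$MU_6\big((\mathbb{CP}^\infty)^{m-1}\big)\to\Omega(A,w),\qquad[Y;v_2,\dots,v_m]\mapsto[Y;c_1(Y),v_2,\dots,v_m].$$

As an $MU_*$-module, $MU_*((\mathbb{CP}^\infty)^{m-1})$ is generated by products of projective spaces. By the Milnor–Novikov theorem [S], $MU_*$ is a polynomial ring. Its generators in complex dimensions 1, 2 and 3 may be any classes with Milnor numbers $\pm2$, $\pm3$ and $\pm2$. We have
$$s_1(\mathbb{CP}^1)=2,\qquad s_2(\mathbb{CP}^2)=3,\qquad s_3(\mathbb{CP}^3)+s_3(H_{2,2})=4-6=-2.$$
Hence $MU_6((\mathbb{CP}^\infty)^{m-1})$ is generated by maps from models.

*Suppose $w=0$.* Then $\Omega(A,w)=\Omega_6^{\rm Spin}(K(\mathbb Z^m,2))$. By [Z] (see also [O2, §3.2]), a class in this group is determined by the integers
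$$\mu_{ijk}=\langle v_iv_jv_k,[Y]\rangle,\qquad \hat a_i=\tfrac1{24}\langle4v_i^3-p_1(Y)v_i,[Y]\rangle,$$
and these satisfy $\mu_{iij}\equiv\mu_{ijj}\pmod2$.

Let $a,b,c$ be the standard degree 2 classes of $Q$, and $h$ that of $\mathbb{CP}^3$. Then $p_1(Q)=0$ and $p_1(\mathbb{CP}^3)=4h^2$. Consider the following markings, in which all unlisted classes are zero and $i,j,k$ are distinct.

| Model | Marking | Invariants |
|---|---|---|
| $Q$ | $(v_i,v_j,v_k)=(a,b,c)$ | $\mu_{ijk}=1$ |
| $\mathbb{CP}^3$ | $v_i=v_j=h$ | $(\mu_{iij},\mu_{ijj})=(1,1)$ |
| $Q$ | $v_i=a+b,\ v_j=c$ | $(\mu_{iij},\mu_{ijj})=(2,0)$ |
| $\mathbb{CP}^3$ | $v_i=h$ | $(\mu_{iii},\hat a_i)=(1,0)$ |
| $Q$ | $v_i=a+b+c$ | $(\mu_{iii},\hat a_i)=(6,1)$ |

By subtracting multiples of these classes, we kill first the invariants with three distinct indices, then those with two, and then those with one. No stage disturbs an earlier one. This completes Step 1.

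**Step 2: making $f$ onto.** Return to the original $X$ and $A$. By Step 1, $[X,\mathrm{id}]$ is represented by a connected sum $(Y,f)$ of marked models.

Every $a\in A$ is in the image of a marking of some model: use $\mathbb{CP}^3$ if $w(a)=0$, and $\mathbb{CP}^2\times\mathbb{CP}^1$ if $w(a)=1$. Adding such a model together with its oppositely oriented copy does not change the bordism class. So we may assume that $f$ is onto. The manifold $Y$ has a good involution, with fixed set $F$.

**Step 3: making $f$ injective.** Let $a\in\ker f$, so that $w_2(Y)(a)=0$. By general position, $a$ is represented by a sphere $S\subset Y\setminus F$ which embeds in $(Y\setminus F)/G$. Frame $S$, transport the framing to $\tau S$, and do surgery on both spheres.

By (S1) and (S3), this replaces $H_2(Y)$ by $H_2(Y)/\langle a\rangle$. It preserves the bordism class, the fixed set, and the surjectivity of $f$ and $\delta$. Finitely many such steps kill $\ker f$. ∎

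## 5. Changing the fixed set

**Lemma 5.1.** *Let $\tau$ be a real involution on $Y$ with fixed set $F$.*

(a) *Let $\gamma\subset F$ be a framed embedded circle, and let $a\in H_2(Y)$ reduce to $\delta[\gamma]$. There is an equivariant surgery on an invariant 2-sphere of class $a$ whose trace has, as its fixed set, the trace of the surgery on $\gamma$. If $\tau$ is good, so is the new involution.*

(b) *Suppose $H_2(Y)$ has no 2-torsion, and let $\Sigma\subset F$ be an embedded 2-sphere. Then $\Sigma$ is null-homologous in $Y$. There is an equivariant surgery on $\Sigma\subset Y$ whose trace has, as its fixed set, the trace of the surgery on $\Sigma\subset F$.*

*Proof.* (a) Let $C$ be the complement of an open invariant tubular neighbourhood of $F$. Since $F$ has codimension 3, the space $C$ is simply connected and $\pi_2(C)\to H_2(Y)$ is onto.

A nowhere zero section of $\nu|_\gamma$ gives an invariant annulus around $\gamma$, whose two boundary circles lie in $\partial C$ and are exchanged by $\tau$. Fill one of them with a disc $D\subset C$. By general position we may assume that $D$ continues the annulus smoothly and embeds in the 6-manifold $C/G$. The annulus, $D$ and $\tau D$ form an embedded sphere $S$, on which $\tau$ is a reflection with fixed circle $\gamma$. Its class reduces to $\delta[\gamma]$. Changing $D$ by $b\in\pi_2(C)$ changes $[S]$ by twice the image of $b$. So we can arrange that $[S]=a$.

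Let $\xi$ be the normal bundle of $S$. Over $\gamma$ it splits into eigenbundles $\xi_+\oplus\xi_-$ of rank 2. Here $\xi_+$ is the normal bundle of $\gamma$ in $F$, with its given framing. Since $\xi$ is trivial over a hemisphere, $\xi_-$ is orientable, hence trivial. The map $\pi_1SO(2)\to\pi_1SO(4)$ is onto, so we can frame $\xi_-$ in such a way that the combined framing extends over one hemisphere. Extend it over the other hemisphere by equivariance. After smoothing and averaging, we obtain an equivariant isomorphism $\xi\cong S\times\mathbb R^{2,2}$.

We may therefore attach the handle $D(\mathbb R^{2,1})\times D(\mathbb R^{2,2})$ along $S$. Its fixed set is a handle $D^2\times D^2$, attached along $\gamma$ with the given framing.

Let $T$ be the trace and $F'$ the new fixed set. If $F$ is connected, so is $F'$. The map $H_1(F')\to H_1(T^\tau)$ is onto, so (S1) and (S3) show that surjectivity of $\delta$ is preserved.

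(b) We have $[\Sigma]=\tau_*[\Sigma]=-[\Sigma]$ in $H_2(Y)$, so $[\Sigma]=0$. Thus $w_2(\nu|_\Sigma)=w_2(Y)|_\Sigma=0$, and the rank 3 bundle $\nu|_\Sigma$ is trivial. The equivariant normal bundle of $\Sigma$ is therefore $\Sigma\times\mathbb R^{1,3}$. Attach $D(\mathbb R^{3,0})\times D(\mathbb R^{1,3})$, whose fixed set is $D^3\times D^1$. ∎

The next lemma shows that these two kinds of handles suffice.

**Lemma 5.2.** *Let $V$ be a finite-dimensional $\mathbb Z_2$-vector space and $w\in V^*$. Let $F$ and $M$ be nonempty closed 3-manifolds with classes $\phi\in H^1(F;V)$ and $\psi\in H^1(M;V)$. Assume that*

- *$w\phi=w_1(F)$ and $w\psi=w_1(M)$;*
- *$\langle x\phi\smile y\phi\smile z\phi,[F]\rangle=\langle x\psi\smile y\psi\smile z\psi,[M]\rangle$ for all $x,y,z\in V^*$;*
- *$F$ is connected and $\phi:H_1(F)\to V$ is onto.*

*Then there is a bordism $Z$ from $F$ to $M$, built from $F\times I$ using only 2-handles and 3-handles, with a class $\Psi\in H^1(Z;V)$ extending $\phi$ and $\psi$.*

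*Proof.* We first find a bordism $(Z,\Psi)$ with $w\Psi=w_1(Z)$. Recall that $H^*(BV)$ is generated by $V^*=H^1(BV)$.

If $w=0$, orient $F$ and $M$. The group $\Omega_3^{SO}(BV)=H_3(BV)$ is killed by 2, by the Künneth theorem. So it injects into $H_3(BV;\mathbb Z_2)$ and is detected by triple products. This gives an oriented bordism.

If $w\ne0$, write $V=\mathbb Z_2\oplus V'$ with $w$ the first projection. Then $\phi=(w_1(F),\phi')$ and $\psi=(w_1(M),\psi')$. Unoriented bordism of $BV'$ is detected by Stiefel–Whitney numbers of maps [CF]. A closed 3-manifold has $w_2=w_1^2$ and $w_3=0$, so all these numbers are among the given triple products. Hence there is a bordism $(Z,\Psi')$ over $BV'$, and we put $\Psi=(w_1(Z),\Psi')$.

Make $Z$ connected by interior connected sums, and choose a handle decomposition on $F$ without 0-handles or 4-handles. Let $Z_1$ be the union of $F\times I$ and the 1-handles, and let $F_1$ be its upper boundary.

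Choose disjoint embedded circles $c_i\subset F_1$ such that $c_i$ meets the belt sphere of the $i$-th 1-handle transversely once and misses the others. Since $F$ is connected and $\phi$ is onto, we can arrange that $\Psi(c_i)=0$. Then $w_1(F_1)(c_i)=0$, so $c_i$ can be framed.

Let $Z'$ be obtained from $F_1\times I$ by attaching 2-handles along the $c_i$. The class $\Psi|_{F_1}$ extends over $Z'$. By handle cancellation, $Z_1\cup Z'\cong F\times I$, so the upper end of $Z'$, with its class, is $(F,\phi)$. Turned upside down, $Z'$ is a bordism from $(F,\phi)$ to $(F_1,\Psi|_{F_1})$ with only 2-handles. Replace $Z_1$ by this bordism. The classes glue by the Mayer–Vietoris sequence. ∎

## 6. Surgery in the middle dimension

For a lattice $P$, a bar denotes the image in $\bar P=P/2P$.

**Lemma 6.1.** *Let $P$ be a lattice with a unimodular skew-symmetric form, and let $\tau$ be an involution of $P$ with $\tau x\cdot\tau y=-x\cdot y$. Put $P^\pm=\ker(\tau\mp1)$ and $N=(1+\tau)\bar P$. Let $U\subset P^+$ be a direct summand. Let $E\subset\bar P$ be a subspace which contains $\bar U$ and is fixed pointwise by $\tau$. Assume that $N\not\subset E$, and that $y\cdot\tau y=0$ for all $y\in E^\perp$.*

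*Then there is $x\in U^\perp$ such that $\bar x\in E^\perp$, $x\cdot\tau x=0$, and $x,\tau x$ are part of a basis of $P$.*

*Proof.* The summands $P^\pm$ are isotropic, and their ranks add up to the rank of $P$. Hence $(P^+)^\perp=P^+$, the same holds modulo 2, and $P/P^+\cong\mathrm{Hom}(P^+,\mathbb Z)$. The fixed subspace of $\bar P$ is $N^\perp$.

Since $N\not\subset E$, some element of $E^\perp$ is not fixed by $\tau$. Since $U$ is a direct summand, this element lifts to some $x\in U^\perp$. We modify $x$ three times. Each modification preserves the conditions $x\in U^\perp$, $\bar x\in E^\perp$ and $\tau\bar x\neq\bar x$.

*First modification.* The vector $x-\tau x$ is nonzero modulo 2. So it equals $kq$ with $q\in P^-$ primitive and $k$ odd. Choose the sign of $q$ so that $k\equiv1\pmod4$. We have $q\in U^\perp$, because $U^\perp$ is an invariant direct summand. Replace $x$ by $x-\frac{k-1}2q$. This does not change $\bar x$, and now $x-\tau x=q$.

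*Second modification.* Since $q$ is primitive, $x$ is primitive in $P/P^+$. So there is $z_1\in P^+$ with $x\cdot z_1=1$.

Since $\bar x$ is not fixed, it does not lie in $\overline{P^+}+E$. The orthogonal complement of this subspace is $\overline{P^+}\cap E^\perp$. So there is $z_2\in P^+$ with $\bar z_2\in E^\perp$ and $x\cdot z_2$ odd. Put
$$z=z_2-(x\cdot z_2-1)z_1.$$
Then $z\in P^+\subset U^\perp$, $\bar z\in E^\perp$ and $x\cdot z=1$. For $t\in\mathbb Z$ we have
$$(x+tz)\cdot\tau(x+tz)=x\cdot\tau x+2t.$$
The integer $x\cdot\tau x$ is even, because $\bar x\in E^\perp$. Replacing $x$ by a suitable $x+tz$ gives $x\cdot\tau x=0$ and leaves $x-\tau x=q$ unchanged.

*Third modification.* Write $x+\tau x=lp$ with $p\in P^+$ primitive and $l\equiv1\pmod4$. From $x\cdot\tau x=0$ we get $x\cdot p=0$. Replace $x$ by $x-\frac{l-1}2p$. This does not change $\bar x$, and now
$$x+\tau x=p,\qquad x-\tau x=q,\qquad x\cdot\tau x=0.$$

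The vectors $x$ and $\tau x$ are independent. Suppose $\lambda x+\mu\tau x\in P$ with $\lambda,\mu\in\mathbb Q$. Applying $1\pm\tau$ shows that $\lambda\pm\mu\in\mathbb Z$. If $\lambda$ and $\mu$ were both in $\frac12+\mathbb Z$, then $p/2$ would lie in $P$. So both are integers, and $x,\tau x$ span a direct summand. ∎

**Proposition 6.2.** *Let $\tau$ be a real involution on $Y$ with fixed set $F$. Suppose that $H_2(Y)$ has no 2-torsion, $\delta$ is onto, and $\beta(Y)-\beta(F)\ge4$. Then an equivariant surgery on two 3-spheres in $Y\setminus F$ lowers $b_3(Y)$ by 4. It leaves $H_2(Y)$, $F$, $\delta$ and the bordism class of any marking unchanged.*

*Proof.* Let $P=H_3(Y)/\mathrm{Tors}$. The groups $\mathrm{Tors}\,H_3(Y)\cong\mathrm{Tors}\,H_2(Y)$ have odd order, so $\bar P=H_3(Y;\mathbb Z_2)$.

Let $F_1,\dots,F_s$ be the components of $F$. Let $U\subset P^+$ be the smallest direct summand containing the integral classes of the orientable components. Let $E$ be spanned by $\bar U$ and the mod 2 classes of the non-orientable components. Then $E$ is fixed pointwise, contains every $[F_i]$, and has dimension at most $s$.

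Lemma 2.3(b) gives $\dim(E\cap N)\le1$, while Lemma 2.3(a) gives $\dim N\ge2$. So $N\not\subset E$. By Lemma 2.1(c), $y\cdot\tau y=0$ for $y\in E^\perp$. Take $x$ as in Lemma 6.1 and represent it by an embedded sphere $S\subset Y$ transverse to $F$.

If $F_i$ is orientable, the signed count of $S\cap F_i$ is zero. If $F_i$ is non-orientable, the number of points is even. In the latter case the relative sign of two points can be chosen freely, by changing the connecting arc in $F_i$ by an orientation-reversing loop. Since $Y$ is simply connected, the Whitney trick cancels all these points in pairs. The interiors of the Whitney discs miss $S\cup F$ by general position. Thus we can isotope $S$ into the simply connected exterior $C$ of $F$.

After a small isotopy, $S$ projects to a generic immersion in $W=C/G$. Here $\pi_1W=G$, and the orientation character is nontrivial. Wall's self-intersection invariant of the immersion lies in
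$$\mathbb Z[G]/\{\lambda+\lambda^*\}=\mathbb Z_2\cdot1\oplus\mathbb Z\cdot\tau,\qquad\text{where }(a+b\tau)^*=a-b\tau.$$
Its first component vanishes because $S$ is embedded in $C$.

The double points correspond to pairs $\{y,\tau y\}\subset S\cap\tau S$. The two points of a pair have the same sign: $\tau$ reverses the orientation of $Y$, and exchanging two 3-dimensional sheets reverses the sign again. Hence the second component is $\pm\frac12\,x\cdot\tau x=0$.

By [W2, Theorem 5.2], an immersed $k$-sphere in a $2k$-manifold, $k\geq3$, with vanishing self-intersection invariant is regularly homotopic to an embedding. We obtain an embedded 3-sphere in $W$, whose normal bundle is trivial. Its preimage in $C$ consists of two disjoint, equivariantly framed spheres representing $x$ and $\tau x$. Do surgery on them and apply (S2) and (S3). ∎

## 7. Proofs of the theorems

### Proof of Theorem B

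Conditions (1) and (2) are necessary by Lemma 2.2, and (3) is the Smith inequality. Lemma 2.2(b) also shows that $\delta^*$ is injective in the maximal case.

Conversely, assume (1)–(3). Put $A=H_2(X)$, $w=w_2(X)$ and $V=A/2A$, so that $V^*=H^2(X)$. Let $\psi:H_1(M)\to V$ be dual to $\kappa$. It is onto.

**Step 1: the bordism class.** Take $(Y,f)$ from Proposition 4.1, with its good involution and fixed set $F$. Put $\phi=f\delta:H_1(F)\to V$. This map is onto, and $w\phi=w_1(F)$ by Lemma 2.2(a).

By Lemma 2.2(b), the triple products of $(F,\phi)$ equal those of $(Y,f)$. These equal those of $X$ by bordism invariance, and hence those of $(M,\psi)$ by (2). Together with (1), this verifies the hypotheses of Lemma 5.2. Let $(Z,\Psi)$ be the resulting bordism.

**Step 2: the fixed set.** We realize the handles of $Z$ one at a time. We maintain the conditions that $f$ is an isomorphism and that $f\delta$ equals the restriction of $\Psi$ to the current fixed set.

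The attaching circle $\gamma$ of a 2-handle satisfies $\Psi(\gamma)=0$, so $\delta[\gamma]=0$. We apply Lemma 5.1(a) with $a=0$. For a 3-handle we apply Lemma 5.1(b).

In both cases the surgery sphere is null-homologous. By (S1) and (S3), the marking remains an isomorphism and its bordism class is unchanged. On the fixed set of the trace, the classes $f\delta$ and $\Psi$ agree on the lower end. The first homology of that end surjects onto the first homology of the fixed set of the trace, so the two classes agree everywhere.

After the last handle we have $F=M$ and $f\delta=\psi$. In particular, $\delta$ is onto.

**Step 3: the third Betti number.** The involution of $S^3\times S^3$ exchanging the factors is real, with fixed set $S^3$. Equivariant connected sum with it raises $\beta(Y)$ by 2. It does not change $M$, $f$, $\delta$ or the bordism class.

The difference $\beta(Y)-\beta(X)=b_3(Y)-b_3(X)$ is even. So we can make it a nonnegative multiple of 4. As long as it is positive, (3) gives $\beta(Y)-\beta(M)\ge4$, and Proposition 6.2 lowers it by 4. We end with $b_3(Y)=b_3(X)$.

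**Step 4: identification.** Proposition 3.1 gives a diffeomorphism $g:Y\to X$ with $g_*=f$. Then $g\tau g^{-1}$ is a real involution of $X$ with fixed set $M$ and doubling homomorphism $\psi$. ∎

### Proof of Theorem A

A conjugation has $H^3(X)=0$, and its map $\kappa$ is a ring isomorphism. Lemma 2.1(b), applied to $\sigma(w_2(X))$, gives $\kappa(w_2(X))=w_1(M)$. (This necessary condition also follows from [FP].)

Conversely, suppose that $H^3(X)=0$ and that $\kappa$ is given. Then $H_2(X)$ has no 2-torsion, $M$ is connected, and $\kappa|_{H^2(X)}$ satisfies (1)–(3). Theorem B gives a real involution with fixed set $M$ and $\delta^*=\kappa|_{H^2(X)}$. It is a conjugation by Lemma 2.3(c). By (2.1) and Poincaré duality, it induces the given $\kappa$ in all degrees.

For the last assertion, assume only that $H^3(X)=0$. Take $(Y,f)$ from Proposition 4.1, with its good involution and fixed set $F$. Suppose that the surjection $H_1(F;\mathbb Z_2)\to H_2(Y)/2$ induced by $\delta$ has a nonzero element in its kernel. Represent this element by an embedded circle $\gamma$. By Lemma 2.2(a), $w_1(F)(\gamma)=0$, so $\gamma$ can be framed. Apply Lemma 5.1(a) with $a=0$.

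Some closed surface in $F$ meets $\gamma$ an odd number of times. So the meridian of $\gamma$ is null-homologous modulo 2 in the exterior of $\gamma$. The new fixed set therefore has first mod 2 homology $H_1(F;\mathbb Z_2)/\langle\gamma\rangle$. The new involution is good, and $f$ and the bordism class are unchanged.

After finitely many steps, $\kappa=\delta^*f^*:H^2(X)\to H^1(F)$ is bijective. It satisfies (1) and (2) by Lemma 2.2 and bordism invariance. Also
$$\beta(F)=2+2\dim H^2(X)=\beta(X).$$
Theorem B and Lemma 2.3(c) now give a conjugation on $X$. ∎

### Proof of Theorem C

Let $X$ be a closed simply connected 6-manifold, and take $X'$ as in Lemma 3.2. Then $H^3(X')=0$. The conjugation on $X'$ constructed above is a good maximal involution. We show that the existence of a good maximal involution is preserved by surgery on a 2-sphere.

Let $Y$ have such an involution, with fixed set $F$. Let $Y'$ be obtained by surgery on a class $a\in H_2(Y)$ with $w_2(a)=0$. The surgery lowers the Euler characteristic
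$$\chi(Y)=2+2\dim H^2(Y)-\dim H^3(Y)$$
by 2. By (S1), any surgery on a sphere of class $a$ produces $Y'$. So we may use Lemma 5.1(a), which gives a good involution on $Y'$ with some fixed set $F'$. It remains to choose $\gamma$ so that this involution is maximal.

*Suppose $a\in2H_2(Y)$.* Then $\dim H^2$ is unchanged, so $\beta(Y')=\beta(Y)+2$. Take $\gamma$ to be a zero-framed unknot in a ball of $F$. Then $F'=F\,\#\,(S^1\times S^2)$, and $\beta(F')=\beta(F)+2=\beta(Y')$.

*Suppose $a\notin2H_2(Y)$.* Then $\dim H^2$ drops by 1, so $\beta(Y')=\beta(Y)-2$. Choose an embedded circle $\gamma\subset F$ with $\delta[\gamma]\equiv a$. It can be framed, since $w_1(F)(\gamma)=w_2(Y)(a)=0$ by Lemma 2.2(a). The group $H_1(F';\mathbb Z_2)$ surjects onto $H_1(F;\mathbb Z_2)/\langle\gamma\rangle$, so
$$\beta(F')\ge\beta(F)-2=\beta(Y').$$
The Smith inequality forces equality.

By induction, $X$ has a maximal real involution with connected fixed set $F$.

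For each odd $p\ge1$, the construction in Theorem A gives a real involution on $S^6$ whose fixed set is the lens space $L(p,1)$. Equivariant connected sum gives a maximal real involution on $X\,\#\,S^6\cong X$. Its fixed set is connected and has first homology $H_1(F)\oplus\mathbb Z/p$. These groups are pairwise non-isomorphic, so the involutions are pairwise non-conjugate. ∎
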